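\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\rest}{{\restriction}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}

\title[No nowhere dense ultrafilters by ccc forcing]{No nowhere dense ultrafilters by ccc forcing, with arbitrarily large dominating number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\lambda$ be an uncountable regular cardinal and let $\kappa=\kappa^\lambda$ be infinite. We construct in ZFC a ccc forcing which forces that $\mathfrak p=\mathfrak d=\lambda$, that $\mathfrak c=\kappa$, and that there is no nowhere dense ultrafilter. In particular, every model of ZFC has a ccc extension without P-points, and the nonexistence of P-points is consistent with $\mathfrak d>\aleph_1$.
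\end{abstract}

\maketitle

\section{Introduction}

All ultrafilters are nonprincipal ultrafilters on $\omega$. Following Baumgartner \cite{Ba}, an ultrafilter $\cU$ is \emph{nowhere dense} if for every $f\colon\omega\to\mathbb Q$ there is $A\in\cU$ with $f[A]$ nowhere dense. Every P-point is nowhere dense.

\subsection*{Previous results}
Shelah proved that consistently there are no P-points (see \cite{Wi}), and Mekler \cite{Me} extended this to P-measures. Shelah \cite{Sh} later proved that consistently there are no nowhere dense ultrafilters. His proof uses a countable support iteration over a model of CH and a diamond principle, and gives $\mathfrak c=\aleph_2$.

Chodounsk\'y and Guzm\'an \cite{CG} obtained models without P-points in which $\mathfrak c$ is arbitrarily large; see also \cite{CGV}. The strongest previous result I know of is due to Cancino-Manr\'iquez and Zapletal \cite{CZ}. In their solution of Isbell's problem they obtained models without nowhere dense ultrafilters in which $\mathfrak c$ is arbitrarily large.

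All these models are $\omega^\omega$-bounding extensions of models of CH, so they satisfy $\mathfrak d=\aleph_1$. To my knowledge no model without P-points and with $\mathfrak d>\aleph_1$ was known. Moreover, the forcings used are not ccc. Hart and van Mill \cite{HvM} record as open the problem whether ccc forcing can produce a model without P-points, in particular over $L$. In the opposite direction, Dow and Guzm\'an \cite{DG} showed that P-points exist after adding fewer than $\aleph_\omega$ random reals to a model of CH.

\subsection*{The new result}
We remove both restrictions, and we assume nothing about the ground model. Below, $\cM$ is the meager ideal, and ``almost disjoint'' means that pairwise intersections are finite.

\begin{theorem}\label{main}
Let $\lambda$ be an uncountable regular cardinal and $\kappa$ an infinite cardinal with $\kappa^\lambda=\kappa$. There is a ccc forcing which forces the following.
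\begin{enumerate}
\item[(a)] $\mathfrak p=\cof(\cM)=\lambda$ and $\mathfrak c=\kappa$. In particular $\mathfrak b=\mathfrak d=\lambda$.
\item[(b)] Let $\cI$ be an ideal on $\omega$ containing the finite sets, and suppose that there is no almost disjoint family of $\mathfrak c$ sets outside $\cI$. Then there is $f\colon\omega\to\mathbb Q$ such that $f^{-1}[N]\in\cI$ for every nowhere dense $N\subseteq\mathbb Q$. In particular, there is no nowhere dense ultrafilter.
\item[(c)] There is no P-point in any further ccc $\omega^\omega$-bounding extension, for instance after adding any number of random reals.
\end{enumerate}
\end{theorem}

By Ketonen's theorem, $\mathfrak d=\mathfrak c$ implies that P-points exist. Applied over a model of GCH, Theorem~\ref{main} shows that $\mathfrak d<\mathfrak c$ is the only restriction on regular uncountable values of $\mathfrak d$ and $\mathfrak c$ in a model without nowhere dense ultrafilters. By Bell's theorem, our models satisfy Martin's axiom for $\sigma$-centered posets and fewer than $\lambda$ dense sets. See \cite{Bl} for these two theorems and for the standard inequalities between cardinal characteristics.

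A model with neither P-points nor Q-points would have to satisfy $\mathfrak d>\aleph_1$. We do not obtain such a model: ours satisfy $\operatorname{cov}(\cM)=\mathfrak d$, so they contain Q-points.

\subsection*{The method}
We add a function $f_\alpha\colon\omega\to2^\omega$ for each ground model branch $\alpha$ of the tree ${}^{<\lambda}\kappa$. We also add nowhere dense sets $K_{\xi,n}$, for $\xi<\lambda$ and $n<\omega$, such that:
\begin{itemize}
\item every nowhere dense set is contained in some $K_{\xi,n}$;
\item if $\alpha$ and $\beta$ first differ at $\xi$, then $f_\alpha^{-1}[K_{\xi,n}]\cap f_\beta^{-1}[K_{\xi,n}]$ is finite.
\end{itemize}
A diagonal argument along the tree then gives (b).

There is one forcing for each level of the tree. Every way of continuing the nodes of one level to a higher level gives a complete embedding. The sets $K_{\xi,n}$ are shared by all the resulting copies, which are amalgamated by means of a group of translations.

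Amalgamation of ccc forcings goes back to Shelah \cite{Sh84}, and systems of ccc forcings with many embeddings between levels appear in Irrgang \cite{Ir}. The device of translating a whole tail of a sequence, so that two continuations produce disjoint sets, is inspired by \cite{CG}. No results from these three papers are needed in the proof.

\section{Preliminaries}

\subsection*{Forcing with a space}
A nonempty topological space $X$ is regarded as the forcing notion of its nonempty open sets, ordered by inclusion. A ground model union of open sets belongs to a generic filter $G$ if and only if one of its terms does. A sequence $\bar O=(O_k)_{k<\omega}$ of open sets names the set
\[\bar O[G]=\{k:O_k\in G\}.\]

Let $\pi\colon X\to Y$ be a continuous open surjection. If $G$ is generic for $X$, then $\pi G=\{O:\pi^{-1}[O]\in G\}$ is generic for $Y$. Each nonempty open $O\subseteq Y$ is forced into $\pi G$ by $\pi^{-1}[O]$. Hence an arithmetical statement about sets $\bar O[\pi G]$ is forced by $X$ if and only if the corresponding statement is forced by $Y$.

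\subsection*{Nowhere dense sets}
Enumerate the clopen subsets of $2^\omega$ without repetition as $(D_k)_{k<\omega}$. For $b\subseteq\omega$ and $n<\omega$ put
\[K_n(b)=2^\omega\setminus\bigcup\{D_k:k\in b,\ k\ge n\}.\]
This closed set increases with $n$, decreases as $b$ grows, and is clopen when $b$ is finite.

Let $\cH$ consist of the sets
\[H_N=\{k:D_k\cap N=\emptyset\}\quad\text{and}\quad H^D=\{k:D_k\cap D\ne\emptyset\},\]
where $N\subseteq2^\omega$ is nowhere dense and $D$ is nonempty and clopen. Any finitely many members of $\cH$ have infinite intersection. Membership in $\cH$ is arithmetical, since $H$ has the form $H_N$ exactly when $\{D_k:k\in H\}$ is a possibly improper ideal of clopen sets with dense union. Clearly
\begin{equation}\label{cover}
b\subseteq^*H_N\quad\Longrightarrow\quad N\subseteq K_n(b)\text{ for some }n.
\end{equation}

\subsection*{Groups}
Fix a countable group $\Gamma$ of homeomorphisms of $2^\omega$ which acts transitively on the nonempty proper clopen sets. Thus a clopen set $K\ne2^\omega$ has any prescribed finite number of pairwise disjoint translates. For $E\subseteq\Gamma$ write $EK=\bigcup_{h\in E}hK$.

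Fix $z_0\in2^\omega$ and let $Q$ be its orbit. It is countable and dense, so it is homeomorphic to $\mathbb Q$. A subset of $Q$ is nowhere dense in $Q$ if and only if it is nowhere dense in $2^\omega$.

Let $\Lambda$ be the countable group of eventually constant sequences $g\colon\omega\to\Gamma$, with pointwise multiplication. The eventual value of $g$ is denoted by $g(\infty)$. For $h\in\Gamma$ and $m<\omega$, let $h^{[m]}\in\Lambda$ be equal to $1$ below $m$ and to $h$ from $m$ on.

\subsection*{The tree}
Fix $\lambda$ and $\kappa$ as in Theorem~\ref{main}. \emph{Small} means of size less than $\lambda$. For $\xi\le\lambda$ let $T_\xi={}^\xi\kappa$, always computed in the ground model $V$.

Let $\zeta\le\xi$ and $C\subseteq T_\zeta$. A \emph{lifting} of $C$ is a map $\rho\colon C\to T_\xi$ with $\rho(t)\supseteq t$ for all $t\in C$. A \emph{section} is a lifting of all of $T_\zeta$. Every lifting extends to a section. If $\zeta\le\eta\le\xi$, then every section $T_\zeta\to T_\xi$ is a composition of sections $T_\zeta\to T_\eta\to T_\xi$.

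\section{The construction}

By recursion on $\xi\le\lambda$ we define:
\begin{itemize}
\item a space $X_\xi$ with a specified subbase;
\item a binary operation $a\cdot x$ on $X_\xi$, for which we write $\varphi_a(x)=a\cdot x$;
\item if $\xi<\lambda$, a set $J_\xi$ of \emph{tasks}.
\end{itemize}
A \emph{basic set} is a finite intersection of subbasic sets. Let $\cO_\xi$ be the family of countable unions of basic sets; it contains $\emptyset$ and $X_\xi$. A \emph{code on $X_\xi$} is an $\omega$-sequence of members of $\cO_\xi$.

Each task $j\in J_\xi$ comes with a small set $C_j\subseteq T_\xi$ and a set $\cA_j$ of codes on $X_\xi$. The task is to add a pseudointersection of the sets named by $\cA_j$.

\subsection{Points}
The \emph{coordinates} of $X_\xi$ are:
\begin{itemize}
\item the nodes $t\in T_\xi$, with $\supp t=\{t\}$;
\item the pairs $(j,\rho)$, where $j\in J_\zeta$ for some $\zeta<\xi$ and $\rho\colon C_j\to T_\xi$ is a lifting. We put $\supp(j,\rho)=\rho[C_j]$ and say that $(j,\rho)$ is \emph{born at} $\zeta$.
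\end{itemize}
A point $x\in X_\xi$ is any function on the coordinates with $x(t)\in\Lambda$ and $x(j,\rho)\in[\omega]^{<\omega}$. Thus $X_\xi$ is a product of countable sets. By the \emph{product topology} we mean the product of the discrete topologies. The topology we force with will be coarser. Let $\mathbf 1$ be the point all of whose values are $1$ or $\emptyset$.

For $C\subseteq T_\xi$ write $x\equiv_Cy$ if $x$ and $y$ agree at all coordinates with support contained in $C$. A subset of $X_\xi$ is \emph{supported by $C$} if it is a union of $\equiv_C$-classes.

A section $\sigma\colon T_\zeta\to T_\xi$ maps coordinates of $X_\zeta$ to coordinates of $X_\xi$, if we put $\sigma(j,\rho)=(j,\sigma\rho)$. Define
\[\pi_\sigma\colon X_\xi\to X_\zeta,\qquad(\pi_\sigma x)(i)=x(\sigma(i)).\]
Then $\pi_{\sigma\tau}=\pi_\tau\pi_\sigma$, and
\begin{equation}\label{local}
\sigma\rest C=\sigma'\rest C\ \text{ and }\ x\equiv_{\sigma[C]}x'
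\quad\Longrightarrow\quad\pi_\sigma x\equiv_C\pi_{\sigma'}x'.
\end{equation}

\subsection{Tasks}
Once the space $X_\xi$ is defined, $J_\xi$ consists of the following.
\begin{itemize}
\item The \emph{ordinary tasks} $j=(\xi,C,\cA)$, with $C_j=C$ and $\cA_j=\cA$. Here $C\subseteq T_\xi$ is small, $\cA$ is a small set of codes all of whose terms are supported by $C$, and $X_\xi$ forces that any finitely many of the sets named by $\cA$ have infinite intersection.
\item One \emph{special task} $*_\xi$. Here $C_{*_\xi}=\emptyset$, and $\cA_{*_\xi}$ is the set of all codes on $X_\xi$ which are forced to name a member of $\cH$. There is no restriction on their supports.
\end{itemize}
The special task gives just one coordinate in each later space. We denote this coordinate by $*_\xi$ too.

For $c\in X_\xi$ and a code $\bar O$, let $\bar O^c=(\varphi_c^{-1}[O_k])_{k<\omega}$. For an ordinary task $j=(\xi,C,\cA)$, let
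\[j^c=(\xi,C,\{\bar O^c:\bar O\in\cA\}).\]

\subsection{The operation}
For $a,x\in X_\xi$ define
\begin{align*}
(a\cdot x)(t)&=a(t)x(t),\\
(a\cdot x)(*_\zeta)&=x(*_\zeta),\\
(a\cdot x)(j,\rho)&=a(j,\rho)\mathbin\triangle x(j^{\pi_\sigma a},\rho)\qquad(j\in J_\zeta\text{ ordinary}).
\end{align*}
In the last line $\sigma\colon T_\zeta\to T_\xi$ is any section extending $\rho$. We check below that the choice does not matter.

\subsection{The topology}
The only coordinate of $X_0$ is the empty node, so $X_0=\Lambda$. Its subbasic sets are the sets $\{g:g(k)=h\}$, for $k<\omega$ and $h\in\Gamma$.

For $\xi>0$ the subbase of $X_\xi$ contains:
\begin{enumerate}
\item[(B1)] the \emph{pullbacks} $\pi_\sigma^{-1}[O]$, where $\zeta<\xi$, $O\in\cO_\zeta$, and $\sigma\colon T_\zeta\to T_\xi$ is a section.
\end{enumerate}
If $\xi$ is a limit ordinal, it contains nothing else. If $\xi=\zeta+1$, it also contains the sets (B2)--(B4) below. For $x\in X_{\zeta+1}$ we abbreviate $K_n(x(*_\zeta))$ to $K_n(x)$.
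\begin{enumerate}
\item[(B2)] The sets $\{x:k\in x(i)\}$ and $\{x:k\notin x(i)\}$, where $i$ is born at $\zeta$ and $k<\omega$.
\item[(B3)] The \emph{promises}
\[P(j,\sigma,\bar O,e)=\{x:\pi_\sigma x\in O_k\text{ for all }k\in x(j,\sigma\rest C_j)\setminus e\},\]
where $j\in J_\zeta$, $\bar O\in\cA_j$, $e\in[\omega]^{<\omega}$, and $\sigma\colon T_\zeta\to T_{\zeta+1}$ is a section.
\item[(B4)] The \emph{separation sets} $S(s,s',g,g',n,r)$. Here $s\ne s'$ are nodes of $T_{\zeta+1}$ extending the same $t\in T_\zeta$, while $g,g'\in\Lambda$ and $n,r<\omega$. The set consists of all $x$ such that for every $k\ge r$,
\begin{equation}\label{sep}
\bigl(g(k)\,x(s)(k)\bigr)^{-1}K_n(x)\ \cap\ \bigl(g'(k)\,x(s')(k)\bigr)^{-1}K_n(x)=\emptyset.
\end{equation}
We say that this separation set lies \emph{above $t$}.
\end{enumerate}
We will use two immediate properties of \eqref{sep}. It is preserved when $x(*_\zeta)$ is enlarged. Its truth value does not change when $x(s)$ and $x(s')$ are multiplied on the right by the same element of $\Lambda$.

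\begin{lemma}\label{recursion}
The recursion is well defined, and the following hold for all $\xi\le\lambda$.
\begin{enumerate}
\item[(i)] Each member of $\cO_\xi$ is open in the product topology and has a small support. Also $|\cO_\xi|\le\kappa$.
\item[(ii)] If $a\equiv_Ca'$ and $x\equiv_Cx'$, then $a\cdot x\equiv_Ca'\cdot x'$.
\item[(iii)] $\pi_\sigma(a\cdot x)=\pi_\sigma a\cdot\pi_\sigma x$ for every section $\sigma$ into $T_\xi$.
\item[(iv)] $\varphi_{\mathbf 1}$ is the identity and $\varphi_a\varphi_{a'}=\varphi_{a\cdot a'}$. Each $\varphi_a$ is a bijection whose inverse has the form $\varphi_{a'}$.
\item[(v)] If $O\in\cO_\xi$, then $\varphi_a^{-1}[O]\in\cO_\xi$. Hence each $\varphi_a$ is a homeomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
The case $\xi=0$ is clear. Assume the lemma below $\xi$, and let $\zeta<\xi$ and $c,c'\in X_\zeta$. Since $\varphi_c$ is a homeomorphism preserving $\cO_\zeta$, the set $\cA_{*_\zeta}$ is closed under $\bar O\mapsto\bar O^c$.

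By (ii), if $O$ is supported by $C$, then $\varphi_c^{-1}[O]$ is supported by $C$ and depends only on the $\equiv_C$-class of $c$. So for ordinary $j\in J_\zeta$, the triple $j^c$ is an ordinary task, and
\begin{equation}\label{tasks}
c\equiv_{C_j}c'\ \Longrightarrow\ j^c=j^{c'}.
\end{equation}
By (iv), $(j^c)^{c'}=j^{c\cdot c'}$, and $j\mapsto j^c$ permutes the ordinary tasks with any given $C_j$. By \eqref{local} and \eqref{tasks}, the operation on $X_\xi$ is well defined and satisfies (ii).

(i) The maps $\pi_\sigma$ are continuous for the product topologies, so pullbacks are product-open. Once the finite set $x(j,\sigma\rest C_j)$ is fixed, a promise is a finite intersection of pullbacks, so promises are product-open. The sets (B2) and (B4) depend on finitely many coordinates.

If $C$ supports $O$, then $\sigma[C]$ supports $\pi_\sigma^{-1}[O]$, and this pullback is determined by $O$ and $\sigma\rest C$. A promise is determined by one coordinate, a finite set, and countably many pullbacks. Since $\lambda$ is regular and uncountable, all members of $\cO_\xi$ have small supports. Since $\kappa^\lambda=\kappa$, there are at most $\kappa$ earlier tasks, coordinates, subbasic sets, and members of $\cO_\xi$.

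(iii) This is clear at nodes and at special coordinates. For an ordinary coordinate $(j,\rho)$ take a section $\tau\supseteq\rho$. Both sides have the value
\[a(j,\sigma\rho)\mathbin\triangle x(j^{\pi_{\sigma\tau}a},\sigma\rho).\]

(iv) Clearly $\varphi_{\mathbf 1}$ is the identity. Associativity needs checking only at an ordinary coordinate $(j,\rho)$. Take a section $\sigma\supseteq\rho$, and put $c=\pi_\sigma a$ and $c'=\pi_\sigma a'$. By (iii), both $a\cdot(a'\cdot x)$ and $(a\cdot a')\cdot x$ have the value
\[a(j,\rho)\mathbin\triangle a'(j^c,\rho)\mathbin\triangle x(j^{c\cdot c'},\rho).\]
The map $\varphi_a$ is a permutation of coordinates followed by coordinatewise bijections, so it is a bijection. Choose $a'$ with $a\cdot a'=\mathbf 1$. Then $\varphi_{a'}=\varphi_a^{-1}$.

(v) It suffices to consider subbasic sets. Pullbacks are handled by (iii) and the induction hypothesis. The preimage of a set of type (B2) is of type (B2). The preimage of $S(s,s',g,g',n,r)$ is $S(s,s',ga(s),g'a(s'),n,r)$.

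For a promise $P(j,\sigma,\bar O,e)$, put $\rho=\sigma\rest C_j$ and $c=\pi_\sigma a$. If $j$ is special, its preimage is $P(j,\sigma,\bar O^c,e)$. If $j$ is ordinary and $d=a(j,\rho)$, its preimage is
\[P(j^c,\sigma,\bar O^c,e\cup d)\cap\bigcap_{k\in d\setminus e}\Bigl(\{x:k\in x(j^c,\rho)\}\cup\pi_\sigma^{-1}\bigl[\varphi_c^{-1}[O_k]\bigr]\Bigr).\]
All these sets belong to $\cO_\xi$.
\end{proof}

\textbf{The forcing for Theorem~\ref{main} is $X_\lambda$.} A product of countable discrete spaces is ccc, by the $\Delta$-system lemma. By (i), the topology of $X_\lambda$ is coarser than such a product topology. Hence \emph{$X_\lambda$ is ccc}. It has a base of size at most $\kappa$.

\section{Projections}

Let $\zeta<\xi\le\lambda$. Call a coordinate of $X_\xi$ \emph{$\zeta$-new} if it is born at an ordinal $\ge\zeta$. Every other coordinate has the form $\sigma(i)$, for a unique coordinate $i$ of $X_\zeta$ and some section $\sigma\colon T_\zeta\to T_\xi$. If $\sigma(i)=\sigma'(i)$, then $\sigma$ and $\sigma'$ agree on $\supp i$.

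\begin{lemma}[Gluing]\label{glue}
Let $a\in X_\xi$. Suppose that a point $y_\sigma\in X_\zeta$ is given for each section $\sigma\colon T_\zeta\to T_\xi$, and that $y_\sigma\equiv_Cy_{\sigma'}$ whenever $\sigma\rest C=\sigma'\rest C$. Then there is a unique $x\in X_\xi$ which agrees with $a$ at the $\zeta$-new coordinates and satisfies
\[\pi_\sigma x=\pi_\sigma a\cdot y_\sigma\quad\text{for all }\sigma.\]
\end{lemma}

\begin{proof}
Put $x(\sigma(i))=(\pi_\sigma a\cdot y_\sigma)(i)$. This is well defined by \eqref{local} and Lemma~\ref{recursion}(ii), applied with $C=\supp i$.
\end{proof}

Write $\ell_a(y)$ for the point obtained when all $y_\sigma$ equal $y$. This defines a map $\ell_a\colon X_\zeta\to X_\xi$ with
\begin{equation}\label{slice}
\pi_\sigma\circ\ell_a=\varphi_{\pi_\sigma a},\qquad\ell_a(y)(s)=a(s)\,y(s\rest\zeta)\quad(s\in T_\xi).
\end{equation}
The point $a$ is in the range of $\ell_a$. Indeed, $\ell_a(y)=a$ when $y$ agrees with $a$ at the coordinates $*_\eta$, $\eta<\zeta$, and with $\mathbf 1$ elsewhere.

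Let $\xi>0$, and let $U\subseteq X_\xi$ be a basic set, given by a finite list of subbasic sets. By factoring sections, we can arrange that all pullbacks in the list come from one level $\zeta<\xi$. If $\xi$ is a successor, we always take $\zeta$ to be its predecessor. If $\xi$ is a limit, any sufficiently large $\zeta<\xi$ will do. We then say that $U$ is \emph{presented over $\zeta$}.

\begin{lemma}\label{sliceopen}
If $U$ is presented over $\zeta$ and $a\in U$, then $\ell_a^{-1}[U]$ is a nonempty open subset of $X_\zeta$.
\end{lemma}

\begin{proof}
It is nonempty because $a$ is in the range of $\ell_a$. The preimage of a listed pullback is open by \eqref{slice}. In the successor case, the coordinates born at $\zeta$ are constant on the range of $\ell_a$. So the preimage of a listed set of type (B2) is $X_\zeta$, and the preimage of a listed promise is a finite intersection of open sets. The preimage of a listed separation set is $X_\zeta$, by \eqref{slice} and the invariance of \eqref{sep} under right multiplication.
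\end{proof}

\begin{lemma}\label{open}
Every $\pi_\sigma$ is a continuous open surjection.
\end{lemma}

\begin{proof}
We argue by induction on $\xi$, for sections $\sigma\colon T_\eta\to T_\xi$. We may assume $\eta<\xi$. Continuity holds by (B1), and surjectivity follows from \eqref{slice}.

Let $U$ be basic, presented over some $\zeta$ with $\eta\le\zeta<\xi$. Factor $\sigma=\sigma'\tau$ through $T_\zeta$. For each $a\in U$ we have
\[\pi_{\sigma'}a\in\varphi_{\pi_{\sigma'}a}\bigl[\ell_a^{-1}[U]\bigr]\subseteq\pi_{\sigma'}[U],\]
and the middle set is open. Thus $\pi_{\sigma'}[U]$ is open. By the induction hypothesis, so is $\pi_\sigma[U]=\pi_\tau[\pi_{\sigma'}[U]]$.
\end{proof}

\begin{lemma}[Capturing]\label{capture}
Let $(\dot A_l)_{l<\nu}$, where $\nu<\lambda$, be $X_\lambda$-names for subsets of $\omega$. There are $\xi<\lambda$, a section $\sigma\colon T_\xi\to T_\lambda$, and codes $\bar O^l$ on $X_\xi$ such that $X_\lambda$ forces $\dot A_l=\bar O^l[\pi_\sigma\dot G]$ for all $l$.
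\end{lemma}

\begin{proof}
For each $l$ and $k$ choose an antichain which is maximal among the basic sets forcing $k\in\dot A_l$. These antichains are countable. Together they involve a small family of pullbacks $\pi_{\sigma_i}^{-1}[W_i]$, where $W_i\in\cO_{\zeta_i}$ has a small support $C_i$.

The set $B=\bigcup_i\sigma_i[C_i]\subseteq T_\lambda$ is small. Choose $\xi<\lambda$ above all $\zeta_i$ such that $\alpha\mapsto\alpha\rest\xi$ is injective on $B$. Choose a section $\sigma\colon T_\xi\to T_\lambda$ whose range contains $B$, and put $\tau_i(t)=\sigma_i(t)\rest\xi$. Then $\sigma\tau_i$ and $\sigma_i$ agree on $C_i$, so
\[\pi_{\sigma_i}^{-1}[W_i]=\pi_\sigma^{-1}\bigl[\pi_{\tau_i}^{-1}[W_i]\bigr].\]
Hence the union of the antichain chosen for $l$ and $k$ has the form $\pi_\sigma^{-1}[O^l_k]$ with $O^l_k\in\cO_\xi$.
\end{proof}

\section{The generic objects}

Let $G$ be generic for some $X_\xi$. The sets $\{x:x(t)(k)=h\}$ and $\{x:k\in x(j,\rho)\}$ are open, being subbasic sets or pullbacks of such sets from the level at which they first appear. For $t\in T_\xi$ let $\gamma_t(k)$ be the unique $h\in\Gamma$ with $\{x:x(t)(k)=h\}\in G$. Define
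\[f_t(k)=\gamma_t(k)(z_0)\in Q,\qquad b_{(j,\rho)}=\bigl\{k:\{x:k\in x(j,\rho)\}\in G\bigr\}.\]
Write $b_\zeta$ for $b_{*_\zeta}$, and put $K_{\zeta,n}=K_n(b_\zeta)$.

The object which $\pi_\sigma G$ attaches to a coordinate $i$ is the one which $G$ attaches to $\sigma(i)$. In particular, all projections to levels above $\zeta$ give the same $b_\zeta$.

\begin{lemma}\label{add}
Let $U\subseteq X_{\zeta+1}$ be open, let $a\in U$, and let $(j,\rho)$ be born at $\zeta$. For arbitrarily large $k$ there is $x\in U$ with $x(j,\rho)=a(j,\rho)\cup\{k\}$. If $j=*_\zeta$ and $D$ is a nonempty clopen set, we may also require $D_k\cap D\ne\emptyset$.
\end{lemma}

\begin{proof}
We may assume that $U$ is basic and presented over $\zeta$. Let $P(j,\sigma_l,\bar O^l,e_l)$, for $l<L$, be the listed promises concerning the coordinate $(j,\rho)$. Thus $\sigma_l\rest C_j=\rho$. Put $c_l=\pi_{\sigma_l}a$.

If $j$ is ordinary, the tasks $j^{c_l}$ all coincide, by \eqref{local} and \eqref{tasks}. So the codes $(\bar O^l)^{c_l}$ all belong to one task. If $j$ is special, they all belong to $\cA_{*_\zeta}$. In either case $X_\zeta$ forces that the sets they name have infinite intersection. In the special case this remains true after intersecting with $H^D$.

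By Lemma~\ref{sliceopen} there are therefore arbitrarily large $k$, belonging to $H^D$ in the special case, for which we can choose
\[y\in\ell_a^{-1}[U]\cap\bigcap_{l<L}\varphi_{c_l}^{-1}[O^l_k].\]
Take such a $k$ larger than all numbers mentioned in listed sets of type (B2). Obtain $x$ from $\ell_a(y)\in U$ by adding $k$ at the coordinate $(j,\rho)$.

This change does not affect the projections to $X_\zeta$. The promises concerning $(j,\rho)$ still hold, because $\pi_{\sigma_l}x=c_l\cdot y\in O^l_k$. Membership in separation sets is preserved, since $x(*_\zeta)$ can only grow. The other listed sets are unaffected. So $x\in U$.
\end{proof}

\begin{lemma}\label{pseudo}
Let $G$ be generic for $X_\lambda$, and let $\zeta<\lambda$. For each $j\in J_\zeta$ and each section $\sigma\colon T_\zeta\to T_\lambda$ in $V$, the set $b_{(j,\sigma\rest C_j)}$ is infinite and is almost contained in $\bar O[\pi_\sigma G]$ for all $\bar O\in\cA_j$. Each $K_{\zeta,n}$ is nowhere dense.
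\end{lemma}

\begin{proof}
Factoring $\sigma$ through $T_{\zeta+1}$ and using Lemma~\ref{open}, we may replace $X_\lambda$ by $X_{\zeta+1}$. Put $i=(j,\sigma\rest C_j)$. By Lemma~\ref{add} and genericity, $b_i$ is infinite, and $\bigcup\{D_k:k\in b_\zeta,\ k\ge n\}$ is dense for each $n$.

Fix $\bar O\in\cA_j$. The promises $P(j,\sigma,\bar O,e)$ cover $X_{\zeta+1}$ as $e$ varies, so one of them is in $G$. For this $e$ and any $k\in b_i\setminus e$, the set
\[P(j,\sigma,\bar O,e)\cap\{x:k\in x(i)\}\]
belongs to $G$ and is contained in $\pi_\sigma^{-1}[O_k]$. Thus $b_i\setminus e\subseteq\bar O[\pi_\sigma G]$.
\end{proof}

\begin{lemma}\label{hole}
If $U\subseteq X_{\zeta+1}$ is nonempty and open, $E\subseteq\Gamma$ is finite, and $n<\omega$, then there is $a\in U$ with $EK_n(a)\ne2^\omega$.
\end{lemma}

\begin{proof}
We use induction on $|E|$, the empty case being trivial. Suppose that $a\in U$ and that a nonempty clopen set $D$ is disjoint from $EK_n(a)$. Let $h\in\Gamma$. Lemma~\ref{add} gives $x\in U$ with $x(*_\zeta)=a(*_\zeta)\cup\{k\}$, where $k\ge n$ and $D_k\cap h^{-1}D\ne\emptyset$. Then $D\cap hD_k$ is nonempty and disjoint from $(E\cup\{h\})K_n(x)$.
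\end{proof}

\section{Separating the branches}

We now show that the generic filter contains enough separation sets. For this we need to translate the tail of one coordinate while staying inside a given open set. Consider the following statement.

\begin{quote}
$(R_\xi)$\quad Let $U\subseteq X_\xi$ be nonempty and open, $t\in T_\xi$, and $m_0<\omega$. Let $H\subseteq\Gamma$ be finite with $1\in H$. Then there are $m\ge m_0$, $w\in\Lambda$, and points $y_h\in U$ for $h\in H$, such that
\[y_h(t)=h^{[m]}w\quad\text{and}\quad y_h\equiv_{T_\xi\setminus\{t\}}y_1\qquad(h\in H).\]
\end{quote}

\begin{lemma}[Switching]\label{switch}
Assume $(R_\zeta)$. Let $U\subseteq X_\xi$ be presented over $\zeta$, and let $a\in U$, $t\in T_\zeta$ and $m_0<\omega$. Let $H\subseteq\Gamma$ be finite with $1\in H$. Then there are $m\ge m_0$, $w\in\Lambda$, and a point $x^v\in X_\xi$ for each function $v\colon\{s\in T_\xi:s\supseteq t\}\to H$, such that:
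\begin{enumerate}
\item[(1)] $x^v$ agrees with $a$ at the $\zeta$-new coordinates, and it belongs to all sets in the list for $U$, except possibly separation sets above $t$;
\item[(2)] $x^v(s)=a(s)\,v(s)^{[m]}\,w$ for all $s\supseteq t$;
\item[(3)] if $v$ and $v'$ differ only at $s_0$, then $x^v\equiv_{T_\xi\setminus\{s_0\}}x^{v'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply $(R_\zeta)$ to $\ell_a^{-1}[U]$ to get $m$, $w$ and $(y_h)_{h\in H}$. Given $v$, put $y_\sigma=y_{v(\sigma(t))}$. Suppose that $\sigma\rest C=\sigma'\rest C$. If $t\in C$, then $y_\sigma=y_{\sigma'}$. If $t\notin C$, then $y_\sigma\equiv_Cy_{\sigma'}$ by the choice of the $y_h$. So Lemma~\ref{glue} applies and gives a point $x^v$. It satisfies (2).

(1) Membership of $x$ in a listed set of type (B1), (B2) or (B3) depends only on the $\zeta$-new coordinates of $x$ and on $\pi_\sigma x$ for a single $\sigma$. These data are the same for $x^v$ as for the point $\ell_a(y_\sigma)\in U$. If $t'\in T_\zeta$ is different from $t$, then $x^v(s)=a(s)y_1(t')$ for all $s\supseteq t'$. So $x^v$ belongs to the listed separation sets above $t'$, by invariance under right multiplication.

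(3) The two points agree at the $\zeta$-new coordinates. Consider a coordinate $\sigma(i)$ whose support omits $s_0$. Either $t\notin\supp i$ or $\sigma(t)\ne s_0$. In both cases $y_{v(\sigma(t))}\equiv_{\supp i}y_{v'(\sigma(t))}$. By Lemma~\ref{recursion}(ii), $x^v$ and $x^{v'}$ agree at $\sigma(i)$.
\end{proof}

Let $F$ be a finite set of immediate successors of a node $t\in T_\zeta$, let $E\subseteq\Gamma$ be finite, and let $n<\omega$. Call $x\in X_{\zeta+1}$ \emph{$(F,E,n)$-separated} if the sets
\[x(s)(\infty)^{-1}EK_n(x)\qquad(s\in F)\]
are pairwise disjoint. Enlarging $F$, $E$ or $n$ strengthens this property.

\begin{lemma}\label{separate}
Assume $(R_\zeta)$. For all such $F$, $E$ and $n$, every nonempty open $U\subseteq X_{\zeta+1}$ contains an $(F,E,n)$-separated point.
\end{lemma}

\begin{proof}
We may assume that $U$ is basic and presented over $\zeta$. Enlarge $F$, $E$ and $n$ so that for every listed set $S(s,s',g,g',n',r)$ above $t$ we have
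\[s,s'\in F,\qquad g(\infty)^{-1},\,g'(\infty)^{-1}\in E,\qquad n'\le n.\]
By Lemma~\ref{hole}, choose $a\in U$ such that the clopen set $K=EK_n(a)$ is not $2^\omega$. Choose $v(s)\in\Gamma$ for $s\in F$ so that the sets
\[L_s=\bigl(a(s)(\infty)\,v(s)\bigr)^{-1}K\qquad(s\in F)\]
are pairwise disjoint. Put $v(s)=1$ for the other successors $s$ of $t$.

Choose $m_0$ so that the sequences $a(s)$ for $s\in F$, and all sequences $g,g'$ in listed separation sets, are constant from $m_0$ on. Apply Lemma~\ref{switch} with $H$ the range of $v$, and let $x=x^v$. Then $x(*_\zeta)=a(*_\zeta)$, and $x(s)(\infty)^{-1}K=w(\infty)^{-1}L_s$ for $s\in F$. So $x$ is $(F,E,n)$-separated.

It remains to check that $x$ belongs to each listed $S(s,s',g,g',n',r)$ above $t$. Let $k\ge r$. If $k<m$, then the two sets in \eqref{sep} for $x$ are the images under $w(k)^{-1}$ of the corresponding sets for $a$, so they are disjoint. If $k\ge m$, then the first set is
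\[w(k)^{-1}\bigl(a(s)(\infty)\,v(s)\bigr)^{-1}g(\infty)^{-1}K_{n'}(a)\subseteq w(k)^{-1}L_s.\]
Likewise the second is contained in $w(k)^{-1}L_{s'}$. So they are again disjoint, and $x\in U$.
\end{proof}

\begin{lemma}\label{R}
$(R_\xi)$ holds for every $\xi\le\lambda$.
\end{lemma}

\begin{proof}
For $\xi=0$, take any $w\in U$. For all large $m$ we have $h^{[m]}w\in U$ for every $h\in H$.

Let $\xi>0$, and assume the statement below $\xi$. Let $U$, a node $s_0\in T_\xi$, $m_0$ and $H$ be given. We may assume that $U$ is basic and presented over some $\zeta<\xi$. Put $t=s_0\rest\zeta$.

If $\xi$ is a limit, let $a\in U$ be arbitrary and let $F=\emptyset$. If $\xi=\zeta+1$, choose $F$, $E$ and $n$ so that for every listed $S(s,s',g,g',n',r)$ above $t$ and every $h\in H$,
\[s,s'\in F,\qquad(g(\infty)h)^{-1},\,(g'(\infty)h)^{-1}\in E,\qquad n'\le n.\]
Then use $(R_\zeta)$ and Lemma~\ref{separate} to choose an $(F,E,n)$-separated $a\in U$.

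In both cases, increase $m_0$ so that the sequences $a(s)$ for $s\in F\cup\{s_0\}$, and all sequences $g,g'$ in listed separation sets, are constant from $m_0$ on. Put $u=a(s_0)(\infty)$, and apply Lemma~\ref{switch} with the finite set $u^{-1}Hu$. For $h\in H$, let $v_h$ take the value $u^{-1}hu$ at $s_0$ and the value $1$ elsewhere. Let $x_h=x^{v_h}$. Then $x_h\equiv_{T_\xi\setminus\{s_0\}}x_1$, and
\[x_h(s_0)=a(s_0)(u^{-1}hu)^{[m]}w=h^{[m]}\,a(s_0)w.\]
For the other $s\supseteq t$ we have $x_h(s)=a(s)w$. So $m$, $a(s_0)w$ and the points $x_h$ witness $(R_\xi)$, provided that each $x_h$ is in $U$.

In the limit case this follows from Lemma~\ref{switch}(1), since there are no listed separation sets. In the successor case, consider a listed $S(s,s',g,g',n',r)$ above $t$, and let $k\ge r$. If $k<m$, then \eqref{sep} holds for $x_h$ because it holds for $a$. If $k\ge m$, put $h'=h$ if $s=s_0$, and $h'=1$ otherwise. The first set in \eqref{sep} is
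\[w(k)^{-1}a(s)(\infty)^{-1}(g(\infty)h')^{-1}K_{n'}(a)\subseteq w(k)^{-1}a(s)(\infty)^{-1}EK_n(a).\]
The second set satisfies the same inclusion with $s'$ in place of $s$. They are disjoint because $a$ is $(F,E,n)$-separated. Thus $x_h\in U$.
\end{proof}

\begin{lemma}\label{ad}
Let $G$ be generic for $X_\lambda$. If $\alpha,\beta\in T_\lambda$ first differ at $\zeta$, then
\[f_\alpha^{-1}[K_{\zeta,n}]\cap f_\beta^{-1}[K_{\zeta,n}]\]
is finite for every $n$.
\end{lemma}

\begin{proof}
Put $s=\alpha\rest(\zeta+1)$ and $s'=\beta\rest(\zeta+1)$. Project $G$ along a section sending $s$ to $\alpha$ and $s'$ to $\beta$. It then suffices to prove the statement for $f_s$ and $f_{s'}$, with $G$ generic for $X_{\zeta+1}$.

An $(\{s,s'\},\{1\},n)$-separated point belongs to $S_r=S(s,s',1,1,n,r)$ for all large $r$. By Lemmas~\ref{separate} and~\ref{R}, the open set $\bigcup_rS_r$ is dense. So some $S_r$ is in $G$.

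Fix $k\ge r$, and put $h=\gamma_s(k)$ and $h'=\gamma_{s'}(k)$. The set
\[W=S_r\cap\{x:x(s)(k)=h,\ x(s')(k)=h'\}\]
is in $G$. It is covered by the open sets $\{x:d\subseteq x(*_\zeta)\}$, where $d$ ranges over the finite sets with $h^{-1}K_n(d)\cap h'^{-1}K_n(d)=\emptyset$. Hence $d\subseteq b_\zeta$ for one such $d$, and so $h^{-1}K_{\zeta,n}\cap h'^{-1}K_{\zeta,n}=\emptyset$. Therefore $f_s(k)=h(z_0)$ and $f_{s'}(k)=h'(z_0)$ are not both in $K_{\zeta,n}$.
\end{proof}

\section{Proof of Theorem~\ref{main}}

Let $G$ be generic for $X_\lambda$. Cardinals and cofinalities are preserved, since the forcing is ccc.

\begin{lemma}\label{cofinal}
In $V[G]$, let $N_l\subseteq2^\omega$ be nowhere dense for $l<\omega$. There is $\xi<\lambda$ such that each $N_l$ is contained in $K_{\xi,n}$ for some $n$.
\end{lemma}

\begin{proof}
Choose names $\dot A_l$ for the sets $H_{N_l}$ such that the trivial condition forces $\dot A_l\in\cH$. Lemma~\ref{capture} gives $\xi$, $\sigma$ and codes $\bar O^l$. Membership in $\cH$ is arithmetical and $\pi_\sigma$ is a continuous open surjection. So $X_\xi$ forces that each $\bar O^l$ names a member of $\cH$; that is, $\bar O^l\in\cA_{*_\xi}$. By Lemma~\ref{pseudo}, $b_\xi\subseteq^*H_{N_l}$ for every $l$. Now apply \eqref{cover}.
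\end{proof}

\subsection*{Proof of (a)}
By Lemmas~\ref{pseudo} and~\ref{cofinal}, the sets $\bigcup_nK_{\xi,n}$, for $\xi<\lambda$, are meager and cofinal in $\cM$. So $\cof(\cM)\le\lambda$.

Next, take a small family of subsets of $\omega$ in $V[G]$ whose finite intersections are infinite. Choose names for its members so that the trivial condition forces this property. Apply Lemma~\ref{capture}, and let $C$ be a small set supporting all terms of the resulting codes $\bar O^l$. By absoluteness, as in the last proof, $j=(\xi,C,\{\bar O^l:l<\nu\})$ is an ordinary task. By Lemma~\ref{pseudo}, $b_{(j,\sigma\rest C)}$ is an infinite pseudointersection of the family. So $\mathfrak p\ge\lambda$. Since $\mathfrak p\le\mathfrak b\le\mathfrak d\le\cof(\cM)$, all four cardinals equal $\lambda$.

The forcing is ccc and has a dense subset of size at most $\kappa=\kappa^{\aleph_0}$, so $\mathfrak c\le\kappa$. For the reverse inequality we show that the $f_\alpha$, $\alpha\in T_\lambda$, are distinct. By genericity for $X_0$, each $f_\alpha$ takes the value $z_0$ infinitely often. For every $\zeta$, the ground model set $H_{\{z_0\}}$ has a code in $\cA_{*_\zeta}$, with all terms equal to $X_\zeta$ or $\emptyset$. So $z_0\in K_{\zeta,n}$ for some $n$. Lemma~\ref{ad} now gives $f_\alpha\ne f_\beta$ for $\alpha\ne\beta$. Thus $\mathfrak c=\kappa$.

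\subsection*{Proof of (b)}
We state the diagonal argument in a form that also serves for (c).

\begin{lemma}\label{diagonal}
Let $V'$ be a ccc extension of $V[G]$, possibly $V[G]$ itself. In $V'$, let $\cI$ be an ideal on $\omega$ which contains the finite sets, and suppose that there is no almost disjoint family of $\kappa$ sets outside $\cI$. Then there is $\alpha\in T_\lambda$ such that $f_\alpha^{-1}[K_{\xi,n}]\in\cI$ for all $\xi<\lambda$ and $n<\omega$.
\end{lemma}

\begin{proof}
The model $V'$ is a ccc extension of $V$. Fix a name $\dot\cI$ and a condition $p$ in the corresponding generic filter which forces the hypothesis on $\dot\cI$. For $\xi<\lambda$ and $t\in T_\xi$, let $\dot B_t$ name the set
\[\bigl\{i<\kappa:(\exists n)(\exists\alpha\in T_\lambda)\ \bigl(t^\frown\langle i\rangle\subseteq\alpha\text{ and }f_\alpha^{-1}[K_{\xi,n}]\notin\cI\bigr)\bigr\}.\]

We claim that $p$ forces $|\dot B_t|<\kappa$. By K\"onig's theorem, $\operatorname{cf}\kappa>\lambda>\omega$. So if $B_t$ had size $\kappa$, a single $n$ would work for $\kappa$ many $i$. Choosing a witness $\alpha$ for each such $i$, we would obtain from Lemma~\ref{ad} an almost disjoint family of $\kappa$ sets outside $\cI$. This proves the claim.

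By ccc and $\operatorname{cf}\kappa>\omega$, there is a ground model set of size less than $\kappa$ which $p$ forces to contain $\dot B_t$. So, working in $V$, we can choose $i(t)<\kappa$ for each $t$ such that $p\Vdash i(t)\notin\dot B_t$.

Still in $V$, define $\alpha\in T_\lambda$ recursively by $\alpha(\xi)=i(\alpha\rest\xi)$. Then $p$ forces $f_\alpha^{-1}[K_{\xi,n}]\in\dot\cI$ for all $\xi$ and $n$.
\end{proof}

Let $\cI\in V[G]$ be as in (b), and take $\alpha$ from Lemma~\ref{diagonal}. By Lemma~\ref{cofinal}, the function $f_\alpha\colon\omega\to Q$ satisfies $f_\alpha^{-1}[N]\in\cI$ for every nowhere dense $N\subseteq Q$.

If $\cI$ is the dual ideal of an ultrafilter $\cU$, then no two sets outside $\cI$ are almost disjoint, so this applies. It gives $\alpha$ such that $f_\alpha[A]$ is somewhere dense for every $A\in\cU$. Hence $\cU$ is not nowhere dense.

\subsection*{Proof of (c)}
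Let $V'$ be a ccc $\omega^\omega$-bounding extension of $V[G]$, and suppose that $\cU$ is a P-point in $V'$. Apply Lemma~\ref{diagonal} to its dual ideal to get $\alpha$. Let $z\in2^\omega$ be the $\cU$-limit of $f_\alpha$. Since $\cU$ is a P-point, there is $A\in\cU$ along which $f_\alpha$ converges to $z$.

The real $z$ is not Cohen over $V[G]$, so it belongs to a closed nowhere dense set $N$ coded in $V[G]$. Fix in $V$ an injective enumeration $Q=\{q_i:i<\omega\}$. For each $n$, only finitely many $q_i\in f_\alpha[A]$ have distance greater than $2^{-n}$ from $N$. By $\omega^\omega$-bounding there is $r\in\omega^\omega\cap V[G]$ such that, for each $n$, all these indices $i$ are below $r(n)$. The set
\[M=\bigl\{q_i:(\forall n)\ \bigl(i\ge r(n)\Rightarrow\operatorname{dist}(q_i,N)\le2^{-n}\bigr)\bigr\}\]
belongs to $V[G]$ and contains $f_\alpha[A]$. All its accumulation points lie in $N$, so it is nowhere dense.

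By Lemma~\ref{cofinal}, $M\subseteq K_{\xi,n}$ for some $\xi$ and $n$. Then $A\subseteq f_\alpha^{-1}[K_{\xi,n}]\notin\cU$, a contradiction. This completes the proof of Theorem~\ref{main}. \qed

\section{Measures}

A finitely additive probability measure $\mu$ on $\mathcal P(\omega)$ which vanishes on points is a \emph{P-measure} if every decreasing sequence $(A_n)$ has a pseudointersection $A$ with $\mu(A)=\inf_n\mu(A_n)$. The nonexistence of P-measures is strictly stronger than the nonexistence of P-points \cite{BCM}. Part (b) extends Mekler's theorem \cite{Me} to all the values of $\mathfrak d$ and $\mathfrak c$ considered here.

\begin{corollary}
In the model of Theorem~\ref{main}, for every finitely additive probability measure $\mu$ on $\mathcal P(\omega)$ vanishing on points there is $f\colon\omega\to\mathbb Q$ with $\mu(f^{-1}[N])=0$ for all nowhere dense $N$. In particular, there is no P-measure.
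\end{corollary}

\begin{proof}
Every almost disjoint family of sets of positive measure is countable. So (b) applies to the null ideal of $\mu$ and gives $f$, which we regard as a map into $Q$.

Inside the $i$th nonempty clopen set choose a nonempty clopen set $W_i$ with $\mu(f^{-1}[W_i])<2^{-i-2}$. The sets $A_n=\omega\setminus f^{-1}[\bigcup_{i\le n}W_i]$ decrease and have measure greater than $1/2$. If $A$ is a pseudointersection of them, then $f[A]\cap W_i$ is finite for every $i$. So $f[A]$ is nowhere dense, and $\mu(A)=0$. Hence $\mu$ is not a P-measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} J.~E.~Baumgartner, \emph{Ultrafilters on $\omega$}, J. Symbolic Logic 60 (1995), 624--639.

\bibitem{Bl} A.~Blass, \emph{Combinatorial cardinal characteristics of the continuum}, in: Handbook of Set Theory, Springer, 2010, 395--489.

\bibitem{BCM} P.~Borodulin-Nadzieja, J.~Cancino-Manr\'iquez and A.~Morawski, \emph{P-measures in models without P-points}, arXiv:2401.14042.

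\bibitem{CZ} J.~Cancino-Manr\'iquez and J.~Zapletal, \emph{On the Isbell problem}, arXiv:2410.08699.

\bibitem{CG} D.~Chodounsk\'y and O.~Guzm\'an, \emph{There are no P-points in Silver extensions}, Israel J. Math. 232 (2019), 759--773.

\bibitem{CGV} D.~Chodounsk\'y, O.~Guzm\'an and J.~Verner, \emph{An easy proof that there may be no P-points}, arXiv:2608.26454.

\bibitem{DG} A.~Dow and O.~Guzm\'an, \emph{Ultrafilters in the random real model}, arXiv:2507.08346.

\bibitem{HvM} K.~P.~Hart and J.~van Mill, \emph{Problems on $\beta\mathbb N$}, Topology Appl. 364 (2025), 109092.

\bibitem{Ir} B.~Irrgang, \emph{Morasses and finite support iterations}, Proc. Amer. Math. Soc. 137 (2009), 1103--1113.

\bibitem{Me} A.~H.~Mekler, \emph{Finitely additive measures on $\mathbf N$ and the additive property}, Proc. Amer. Math. Soc. 92 (1984), 439--444.

\bibitem{Sh84} S.~Shelah, \emph{Can you take Solovay's inaccessible away?}, Israel J. Math. 48 (1984), 1--47.

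\bibitem{Sh} S.~Shelah, \emph{There may be no nowhere dense ultrafilter}, in: Logic Colloquium '95 (Haifa), Lecture Notes in Logic 11, Springer, 1998, 305--324.

\bibitem{Wi} E.~L.~Wimmers, \emph{The Shelah P-point independence theorem}, Israel J. Math. 43 (1982), 28--48.

\end{thebibliography}

\end{document}
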